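\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}%
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\newcommand{\thind}{\ind^{\text{\th}}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\CK}{\mathcal{K}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cb}{Cb}

\title{Canonical bases in NSOP$_{1}$ theories}
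\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct canonical bases for Kim-independence. In every NSOP$_{1}$ theory, parallelism of types is type-definable, and the resulting hyperimaginaries determine Kim-independence. We deduce that forking and thorn-forking coincide in NSOP$_{1}$ theories that eliminate hyperimaginaries. Answering a question of Kim and d'Elb\'ee, we show that there is a rosy NSOP$_{1}$ theory which is not simple, and that no such theory eliminates hyperimaginaries.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of simplicity theory survives in the larger class of NSOP$_{1}$ theories, which by \cite{MutNSOP2, Che} is also the class of NSOP$_{3}$ theories. The role of non-forking is played there by Kim-independence. Kaplan and Ramsey showed that, over models, it is symmetric and transitive and satisfies the independence theorem \cite{KR, KRtrans}. Dobrowolski, Kim and Ramsey \cite{DKR}, followed by Chernikov, Kim and Ramsey \cite{CKR}, obtained these properties over arbitrary sets under the existence axiom, which holds in the familiar examples though not in general \cite{MutEx}. The one axiom that is lost is base monotonicity.

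A basic tool has nevertheless been missing. Hart, Kim and Pillay \cite{HKP} proved that a type over a model of a simple theory has a \emph{canonical base}: a hyperimaginary which is unchanged by non-forking extension and restriction, and which is the least base over which the type does not fork. Geometric simplicity theory rests on this theorem. Its proof uses base monotonicity and local ranks that detect forking, so it does not carry over to NSOP$_{1}$ theories, and only special cases have been known there. Kim \cite{Kim} defined the \emph{weak canonical base} of a type to be the smallest algebraically closed subset of its domain over which it does not Kim-fork. Assuming existence and elimination of hyperimaginaries, he showed that the type of a total Morley sequence has one. For general types he gave criteria, and he observed that different Morley sequences in the same type may have different weak canonical bases. Bossut extended Kim's results to hyperimaginaries \cite{Bos}, and noted that weak canonical bases exist when Kim-forking is witnessed by stable formulas \cite{BosStable}.

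We show that canonical bases exist in all NSOP$_{1}$ theories. Call two types over models \emph{parallel} if one can be reached from the other by finitely many non-Kim-forking extensions and restrictions. Our main result is that a single intermediate type always suffices, and that it can be chosen in general position (Theorem \ref{two steps}). Hence parallelism is type-definable, and the class of a type $p$ is coded by a hyperimaginary $\Cb(p)$. These hyperimaginaries determine Kim-independence: for models $M\prec N$,
\[
a\ind^{K}_{M}N\quad\text{if and only if}\quad \Cb(aM/N)\in\dcl(M)
\]
(Theorem \ref{canonical bases}). None of this needs the existence axiom. When that axiom holds, the same criterion works over arbitrary sets. When it holds for hyperimaginaries, $\Cb(p)$ is the least base over which $p$ does not Kim-fork, and in Kim's setting every type has a weak canonical base (Theorem \ref{over sets}). As in \cite{HKP}, we begin by proving that having a common extension is a generically transitive relation. In place of a rank argument, we then resample a model alternately over two of its submodels and pass to a limit.

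It follows that Kim-independence can be read off from indiscernible sequences and definable closure alone (Theorem \ref{kernel}). From this we deduce that forking equals thorn-forking in every NSOP$_{1}$ theory that eliminates hyperimaginaries (Theorem \ref{thorn}), which for simple theories is due to Ealy \cite{Ealy}; see also \cite{Adler}. This bears on a question asked independently by Kim and d'Elb\'ee: is there a rosy NSOP$_{1}$ theory which is not simple (see \cite[Question 1.1]{MG})? Equivalently, can some other strict independence relation have the base monotonicity that Kim-independence lacks? Miguel-G\'omez \cite{MG} showed that it cannot if Kim-forking is witnessed by stable formulas. That hypothesis is modelled on the stable forking conjecture, which has since been refuted \cite{FM}. By Theorem \ref{thorn}, it cannot if hyperimaginaries are eliminated.

The last section completes the answer. We construct a rosy NSOP$_{1}$ theory which is not simple, by hiding a parametrized family of Hilbert spaces among its hyperimaginaries (Theorem \ref{example}). We close with two questions.

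\section{Kim-independence and hyperimaginaries}

Let $T$ be a complete theory with monster model $\MM$. By a model we mean a small elementary submodel of $\MM$. Sets and tuples are small but may be infinite, and we identify a set with a fixed enumeration of it.

\subsection{Kim-independence over models}

We write $a\ind_{A}b$ if $\tp(a/Ab)$ does not fork over $A$, and $a\ind^{u}_{M}b$ if $\tp(a/Mb)$ is finitely satisfiable in $M$.

\begin{defn}\label{kim def}
Let $A$ be a set and $M$ a model.
\begin{enumerate}
\item A \emph{Morley sequence} over $A$ is an $A$-indiscernible sequence $\langle a_{i}:i<\omega\rangle$ with $a_{i}\ind_{A}a_{<i}$ for all $i$. A \emph{coheir sequence} over $M$ is one generated by a global type finitely satisfiable in $M$.
\item A formula $\varphi(x,a_{0})$ \emph{Kim-divides} over $A$ if $\{\varphi(x,a_{i}):i<\omega\}$ is inconsistent for some Morley sequence $\langle a_{i}:i<\omega\rangle$ over $A$. It \emph{Kim-forks} over $A$ if it implies a finite disjunction of such formulas. We write $a\ind^{K}_{A}b$ if no formula of $\tp(a/Ab)$ Kim-forks over $A$.
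\item An \emph{$\ind^{K}$-Morley sequence} over $M$ is an $M$-indiscernible sequence with $a_{i}\ind^{K}_{M}a_{<i}$ for all $i$.
\end{enumerate}
\end{defn}

This is the definition of \cite{DKR}. Over models of an NSOP$_{1}$ theory it agrees with the original one \cite[Theorem 7.7]{KR}. Note that $\ind^{u}$ implies $\ind$, which implies $\ind^{K}$. In the next fact, (1)--(3) are from \cite{KR} and (4)--(6) are from \cite{KRtrans}.

\begin{fact}\label{facts}
Suppose $T$ is NSOP$_{1}$ and $M\prec N$ are models.
\begin{enumerate}
\item Symmetry: $a\ind^{K}_{M}b$ if and only if $b\ind^{K}_{M}a$.
\item Extension: if $a\ind^{K}_{M}b$, then for any $c$ there is $a'\equiv_{Mb}a$ with $a'\ind^{K}_{M}bc$. Kim-forking and Kim-dividing over $M$ coincide.
\item Independence theorem: if $a_{0}\equiv_{M}a_{1}$, $a_{0}\ind^{K}_{M}b_{0}$, $a_{1}\ind^{K}_{M}b_{1}$ and $b_{0}\ind^{K}_{M}b_{1}$, then there is $a\ind^{K}_{M}b_{0}b_{1}$ with $a\equiv_{Mb_{i}}a_{i}$ for $i=0,1$.
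\item Transitivity: if $a\ind^{K}_{M}N$ and $a\ind^{K}_{N}b$, then $a\ind^{K}_{M}Nb$.
\item Witnessing: if an $\ind^{K}$-Morley sequence $\langle a_{i}:i<\omega\rangle$ over $M$ is $Mb$-indiscernible, then $a_{0}\ind^{K}_{M}b$.
\item Lifting: if $a\ind^{K}_{M}N$, then every $\ind^{K}$-Morley sequence over $M$ beginning with $a$ is conjugate over $Ma$ to an $\ind^{K}$-Morley sequence over $N$.
\end{enumerate}
\end{fact}

We will use symmetry, monotonicity and finite character without comment.

\begin{rem}\label{easy}
\begin{enumerate}
\item If $T$ is NSOP$_{1}$ and a coheir sequence $I$ over $M$ is $Mb$-indiscernible, then $I\ind^{K}_{M}b$. Indeed, witnessing applies to the sequence of consecutive blocks of $I$ of any fixed finite length.
\item Let $c$ be a tuple with a subtuple enumerating a model $M$. For $c'\equiv c$ write $M(c')$ for the corresponding subtuple of $c'$. Then the condition ``$c'\equiv c$ and $d\ind^{K}_{M(c')}c'$'' on $(d,c')$ is type-definable over $\emptyset$. It is given by $\tp(c)$ together with the formulas $\neg\varphi(d,c')$ for which $\varphi(y,c)$ Kim-forks over $M$.
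\item An $A$-indiscernible sequence remains $A$-indiscernible in some Skolem expansion of $\MM$. To see this, extract an indiscernible sequence in any Skolem expansion and apply an automorphism.
\end{enumerate}
\end{rem}

\subsection{Hyperimaginaries}

A \emph{hyperimaginary} is the class of a tuple modulo an equivalence relation type-definable over $\emptyset$; see \cite{Cas}. We write $\dcl(h)$ for the collection of hyperimaginaries fixed by $\mathrm{Aut}(\MM/h)$, and $\bdd(h)$ for those with small orbit. Recall that $\bdd(M)=\dcl(M)$ for a model $M$, and that an $h$-indiscernible sequence is $\bdd(h)$-indiscernible. The theory \emph{eliminates hyperimaginaries} if every hyperimaginary is interdefinable with a set of imaginaries. The following is standard.

\begin{lem}\label{disjoint}
\begin{enumerate}
\item If $a\ind^{K}_{M}b$, then $\dcl(Ma)\cap\dcl(Mb)=\dcl(M)$.
\item If $h\in\dcl(b)$ and $a\ind_{h}b$, then $\dcl(a)\cap\dcl(b)\subseteq\bdd(h)$.
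\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ lie in the intersection. For a conjugate $b'$ of $b$ over the base, let $e(b')$ be the corresponding conjugate of $e$.

(1) Let $q$ be a global coheir of $\tp(b/M)$. Since $a\ind^{K}_{M}b$, there is $b_{1}\models q|_{Mb}$ with $b_{1}\equiv_{Ma}b$, and so $e(b_{1})=e(b)$. Given $b'\equiv_{M}b$, take $b''\models q|_{Mbb'}$. Then $bb''\equiv_{M}b'b''\equiv_{M}bb_{1}$, so $e(b')=e(b'')=e(b)$.

(2) If $e\notin\bdd(h)$, there is an $h$-indiscernible sequence $\langle b_{i}:i<\omega\rangle$ with $b_{0}=b$ and the $e(b_{i})$ distinct. As $a\ind_{h}b$, we may take it to be $a$-indiscernible, contradicting $e\in\dcl(a)$.
\end{proof}

\section{Parallelism}

\textbf{From here to the end of Section \ref{sec thorn}, $T$ is NSOP$_{1}$.} The existence axiom is assumed only where we say so. In this section, all types are complete types over models, in a fixed tuple of variables $x$.

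\begin{defn}
\begin{enumerate}
\item If $M\prec N$, then $q\in S(N)$ is a \emph{free extension} of $p\in S(M)$ if $p\subseteq q$ and $q$ does not Kim-fork over $M$.
\item We write $p\sim q$ if $p$ and $q$ have a common free extension.
\item \emph{Parallelism}, written $p\parallel q$, is the transitive closure of $\sim$.
\item If $p\in S(N)$ and $N'\equiv N$, then $p_{N'}$ is the corresponding conjugate of $p$.
\end{enumerate}
\end{defn}

By transitivity, a free extension of a free extension is a free extension. In particular,
\begin{equation}\tag{$*$}
\text{if $p'$ is a free extension of $p$ and $p'\sim q$, then $p\sim q$.}
\end{equation}

\begin{lem}\label{sequences}
The following are equivalent for $p\in S(M)$ and $q\in S(N)$.
\begin{enumerate}
\item $p\sim q$.
\item Some sequence of realizations of $p\cup q$ is $\ind^{K}$-Morley both over $M$ and over $N$.
\item $p$ and $q$ have a common free extension over every model containing $MN$.
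\end{enumerate}
Moreover, the set of pairs $(M',N')$ with $M'\equiv M$, $N'\equiv N$ and $p_{M'}\sim q_{N'}$ is type-definable over $\emptyset$.
\end{lem}

\begin{proof}
(1)$\implies$(2). Let $r\in S(U)$ be a common free extension, and take a coheir sequence in $r$ over $U$. By transitivity it is $\ind^{K}$-Morley over $M$ and over $N$.

(2)$\implies$(3). Given a model $U\supseteq MN$, extract a $U$-indiscernible sequence $\langle a_{i}:i<\omega\rangle$ from the given one. This changes neither its type over $M$ nor its type over $N$. By witnessing, $a_{0}\ind^{K}_{M}U$ and $a_{0}\ind^{K}_{N}U$.

(3)$\implies$(1) is trivial.

For the last assertion, apply Remark \ref{easy}(2) with $c'=a_{i}M'$ and $d=a_{<i}$. It shows that ``$\langle a_{i}:i<\omega\rangle$ is an $\ind^{K}$-Morley sequence in $p_{M'}$ over $M'$'' is a type-definable condition on the sequence and $M'$ jointly. The same holds for $q$, so condition (2) is a projection of a type-definable set.
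\end{proof}

The amalgam given by the independence theorem is free over the common base. Without base monotonicity it need not be free over the two sides, but this can be arranged.

\begin{prop}\label{two sided}
Suppose $M\prec N_{0},N_{1}$ and $N_{0}\ind^{K}_{M}N_{1}$. If $p_{0}\in S(N_{0})$ and $p_{1}\in S(N_{1})$ are free extensions of the same $p\in S(M)$, then $p_{0}\sim p_{1}$.
\end{prop}

\begin{proof}
Let $I$ be a coheir sequence in $p$ over $M$. By lifting, for $i=0,1$ there is $I_{i}\equiv_{M}I$ which is an $\ind^{K}$-Morley sequence in $p_{i}$ over $N_{i}$. In particular $I_{i}$ is $N_{i}$-indiscernible, so $I_{i}\ind^{K}_{M}N_{i}$ by Remark \ref{easy}(1). The independence theorem gives $J$ with $J\equiv_{N_{0}}I_{0}$ and $J\equiv_{N_{1}}I_{1}$. Now apply Lemma \ref{sequences}.
\end{proof}

\begin{cor}[Generic transitivity]\label{generic}
Suppose $p_{i}\in S(M_{i})$ for $i\leq 2$. If $p_{0}\sim p_{1}\sim p_{2}$ and $M_{0}\ind^{K}_{M_{1}}M_{2}$, then $p_{0}\sim p_{2}$.
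\end{cor}

\begin{proof}
By extension on both sides, there are models $N_{0}\supseteq M_{0}M_{1}$ and $N_{2}\supseteq M_{1}M_{2}$ with $N_{0}\ind^{K}_{M_{1}}N_{2}$. For $i=0,2$, Lemma \ref{sequences} gives a common free extension $q_{i}\in S(N_{i})$ of $p_{i}$ and $p_{1}$. Then $q_{0}\sim q_{2}$ by Proposition \ref{two sided}, and $p_{0}\sim p_{2}$ by $(*)$.
\end{proof}

The domains along a $\sim$-path may depend on one another arbitrarily, so Corollary \ref{generic} does not apply to such a path directly. The next lemma supplies types to which it does apply. The construction is analogous to alternating projections in a Hilbert space.

\begin{lem}[Alternation lemma]\label{alternation}
Suppose $M_{0},M_{1}\prec N$ and $p\in S(N)$ Kim-forks neither over $M_{0}$ nor over $M_{1}$. Then there are a type $q\in S(U)$ over a model $U$, and $N^{+}\equiv N$, such that:
\begin{enumerate}
\item $q\sim p$, $q\sim p_{N^{+}}$ and $p\sim p_{N^{+}}$.
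\item $U\ind^{K}_{M_{0}}N$, $N^{+}\ind^{K}_{M_{1}}N$ and $N\ind^{K}_{U}N^{+}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $N'\equiv N$, let $M_{0}(N')$ and $M_{1}(N')$ be the corresponding submodels of $N'$. By induction on $k<\omega$ we choose $N_{k}\equiv N$, a model $U_{k}\supseteq N_{k}$ and a free extension $q_{k}\in S(U_{k})$ of $p_{N_{k}}$. Start with $N_{0}=U_{0}=N$ and $q_{0}=p$.

At step $k$, let $C_{k}=M_{0}(N_{k})$ if $k$ is even and $C_{k}=M_{1}(N_{k})$ if $k$ is odd. Choose $N_{k+1}\equiv_{C_{k}}N_{k}$ with
\[
N_{k+1}\ind^{u}_{C_{k}}U_{k}.
\]
Both $q_{k}$ and $p_{N_{k+1}}$ are free extensions of $p_{N_{k}}|_{C_{k}}$. By Proposition \ref{two sided} they have a common free extension, which we take as $q_{k+1}\in S(U_{k+1})$.

Let $U=\bigcup_{k}U_{k}$ and $q=\bigcup_{k}q_{k}$. Then $q$ is a free extension of every $p_{N_{k}}$, so
\begin{equation}\tag{a}
q\sim p_{N_{k}}\quad\text{and}\quad p_{N_{k}}\sim p_{N_{l}}\qquad\text{for all }k,l.
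\end{equation}
By induction on $l>k$, the type $\tp(N_{l}/U_{k})$ is finitely satisfiable in $C_{k}$: a formula over $U_{k}$ satisfied in $N_{l+1}$ is satisfied in $C_{l}\subseteq N_{l}$. If $k$ is odd, then $C_{k-1}=M_{0}(N_{k})$ and $C_{k}=M_{1}(N_{k})$. Hence
\begin{equation}\tag{b}
U_{j}\ind^{K}_{M_{0}(N_{k})}N_{k}\quad\text{and}\quad N_{l}\ind^{K}_{M_{1}(N_{k})}N_{k}\qquad\text{for $k$ odd and }j<k<l.
\end{equation}

Let $s$ be the limit of the global types $\tp(N_{k}/\MM)$ along a non-principal ultrafilter on the odd numbers. Take $N^{+}\models s|_{U}$, and then $N'\models s|_{UN^{+}}$. A condition which is type-definable over a set $B$, and holds of $N_{k}$ for all large odd $k$, holds of every realization of $s|_{B}$. We use this twice, appealing to Lemma \ref{sequences} and Remark \ref{easy}(2) for type-definability. With $B=U$, it shows that
\begin{equation}\tag{c}
q\sim p_{N^{+}},\quad p_{N_{k}}\sim p_{N^{+}}\quad\text{and}\quad N^{+}\ind^{K}_{M_{1}(N_{k})}N_{k}\qquad\text{for all odd }k.
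\end{equation}
With $B=UN^{+}$, it turns (a), (b) and (c) into
\[
q\sim p_{N'},\quad p_{N'}\sim p_{N^{+}},\quad N^{+}\ind^{K}_{M_{1}(N')}N',\quad U_{j}\ind^{K}_{M_{0}(N')}N'\ \text{ for all }j.
\]
So $U\ind^{K}_{M_{0}(N')}N'$. Finally $N'\ind^{u}_{U}N^{+}$, because $s$ is finitely satisfiable in $U$. An automorphism taking $N'$ to $N$ finishes the proof.
\end{proof}

\begin{thm}\label{two steps}
Suppose $p\in S(M)$ and $p'\in S(M')$ are parallel, and let $B$ be any set. Then there is a conjugate $r\in S(D)$ of $p'$ such that
\[
p\sim r\sim p'\quad\text{and}\quad D\ind^{K}_{M'}B.
\]
\end{thm}

\begin{proof}
We first shorten paths of length three.

\medskip
\noindent\textbf{Claim.} If $p_{0}\sim p_{1}\sim p_{2}\sim p_{3}$, where $p_{i}\in S(M_{i})$, then there is a conjugate $r\in S(D)$ of $p_{2}$ with $p_{0}\sim r\sim p_{3}$ and $D\ind^{K}_{M_{2}}B$.

\medskip
\noindent\emph{Proof of claim.} Let $N$ be a model containing $B$ and all four $M_{i}$, and let $t\in S(N)$ be a common free extension of $p_{1}$ and $p_{2}$. Lemma \ref{alternation}, applied to $t$ and $M_{1},M_{2}$, gives $q\in S(U)$ and $t^{+}=t_{N^{+}}$. We have $q\sim t^{+}$ and, by $(*)$, $q\sim p_{1}$ and $t^{+}\sim p_{2}$. Now we apply Corollary \ref{generic} three times:
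\begin{align*}
p_{0}\sim p_{1}\sim q\ &\text{ and }\ M_{0}\ind^{K}_{M_{1}}U &&\text{give } p_{0}\sim q,\\
p_{0}\sim q\sim t^{+}\ &\text{ and }\ M_{0}\ind^{K}_{U}N^{+} &&\text{give } p_{0}\sim t^{+},\\
t^{+}\sim p_{2}\sim p_{3}\ &\text{ and }\ N^{+}\ind^{K}_{M_{2}}M_{3} &&\text{give } t^{+}\sim p_{3}.
\end{align*}
Let $D$ be the copy of $M_{2}$ in $N^{+}$ and let $r=t^{+}|_{D}$. Then $r$ is conjugate to $p_{2}$, and $p_{0}\sim r\sim p_{3}$ by $(*)$. Also $D\ind^{K}_{M_{2}}B$, since $N^{+}\ind^{K}_{M_{2}}N$. \qed

\medskip
By the claim and induction on the length of a path, $p\sim p''\sim p'$ for some $p''$. Apply the claim once more to $p\sim p''\sim p'\sim p'$.
\end{proof}

\begin{cor}\label{type definable}
For each $p\in S(N)$, the equivalence relation $E_{p}$ on realizations of $\tp(N)$ given by $p_{N'}\parallel p_{N''}$ is type-definable over $\emptyset$.
\end{cor}

\begin{proof}
By Theorem \ref{two steps}, $E_{p}(N',N'')$ holds if and only if $p_{N'}\sim p_{D}\sim p_{N''}$ for some $D\equiv N$. Now use Lemma \ref{sequences}.
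\end{proof}

\section{Canonical bases}

\subsection{Over models}

\begin{defn}
The \emph{canonical base} of a type $p$ over a model $N$ is the hyperimaginary $\Cb(p)=N/E_{p}$. We write $\Cb(a/N)$ for $\Cb(\tp(a/N))$.
\end{defn}

In a simple theory this is the canonical base of \cite{HKP}.

\begin{rem}\label{constants}
If $p$ contains a formula $x_{i}=c$, then so does every type parallel to $p$. Indeed, if $p\sim q\in S(D)$, the common free extension shows that $c\ind^{K}_{D}c$, so $c\in D$. It follows that $C\subseteq\dcl(\Cb(aC/N))$ for every $C\subseteq N$.
\end{rem}

\begin{thm}\label{canonical bases}
Let $N$ be a model and $p\in S(N)$.
\begin{enumerate}
\item An automorphism $\sigma$ fixes $\Cb(p)$ if and only if $\sigma(p)\parallel p$. Parallel types have interdefinable canonical bases. In particular, $\Cb(p)\in\dcl(D)$ whenever $p$ is parallel to a type over the model $D$.
\item If $M\prec N$, then $a\ind^{K}_{M}N$ if and only if $\Cb(aM/N)\in\dcl(M)$.
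\item There is a type $r\sim p$ whose domain $D$ satisfies $\dcl(D)\cap\dcl(N)=\bdd(\Cb(p))$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The first assertion is the definition. If $p\parallel q$, then $\sigma(p)\parallel\sigma(q)$, so $\sigma(p)\parallel p$ if and only if $\sigma(q)\parallel q$.

(2) Let $q=\tp(aM/N)$. If $a\ind^{K}_{M}N$, then $q\sim q|_{M}$ and (1) applies. Conversely, suppose $\Cb(q)\in\dcl(M)$. Choose $N'\equiv_{M}N$ with $N\ind^{K}_{M}N'$. Then $q\parallel q_{N'}$, so Theorem \ref{two steps} gives $r\in S(D)$ with $q\sim r$ and $N\ind^{K}_{N'}D$. By transitivity, $N\ind^{K}_{M}D$. By Remark \ref{constants}, $M\prec D$. Let $a'M$ realize a common free extension of $q$ and $r$. Then $N\ind^{K}_{D}a'$, and a second use of transitivity gives $N\ind^{K}_{M}a'$. As $a'\equiv_{N}a$, we are done.

(3) Let $e=\Cb(p)$. Conant and Hanson \cite{CH} proved that, in any theory and for any hyperimaginaries $b$ and $e$, there is $b'\equiv_{e}b$ with $\bdd(be)\cap\bdd(b'e)=\bdd(e)$. Take such a conjugate $N'$ of $N$. Then $p\parallel p_{N'}$, so there is $r\in S(D)$ with $r\sim p$ and $D\ind^{K}_{N'}N$. By Lemma \ref{disjoint}(1), $\dcl(D)\cap\dcl(N)\subseteq\dcl(N')\cap\dcl(N)=\bdd(e)$. The reverse inclusion follows from (1).
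\end{proof}

The base $M$ has to appear on the left in (2). The condition $\Cb(a/N)\in\dcl(M)$ is preserved when $M$ grows, and Kim-independence in general is not.

\begin{cor}[Intersection property]
Suppose $M\prec M_{j}\prec N$ and $a\ind^{K}_{M_{j}}N$ for all $j\in J$. If $\bigcap_{j\in J}\dcl(M_{j})=\dcl(M)$, then $a\ind^{K}_{M}N$.
\end{cor}

\begin{proof}
By Theorem \ref{canonical bases}(1), $\Cb(aM/N)$ lies in each $\dcl(M_{j})$. Apply Theorem \ref{canonical bases}(2).
\end{proof}

\subsection{Over arbitrary bases}

Recall that $T$ has \emph{existence} if no complete type over a set forks over that set. It has \emph{existence for hyperimaginaries} if the same is true over every hyperimaginary. We treat the two cases together. A \emph{base} means a set of parameters in the first case and a hyperimaginary in the second, and $\ind^{K}$ is defined over bases as in Definition \ref{kim def}. The next fact is from \cite{DKR, CKR} in the first case and from \cite{Bos} in the second. We use the second case only for Theorem \ref{over sets}(2).

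\begin{fact}\label{set facts}
Suppose $T$ has existence, or existence for hyperimaginaries, and let $h$ be a base.
\begin{enumerate}
\item Kim-forking and Kim-dividing over $h$ coincide, and $\ind^{K}_{h}$ is symmetric. If $a\ind^{K}_{h}b$ and $a\ind^{K}_{hb}c$, then $a\ind^{K}_{h}bc$.
\item If $a\ind^{K}_{h}b$, then some Morley sequence over $h$ beginning with $a$ is $hb$-indiscernible.
\item (See \cite[Lemma 2.16]{DKR}.) If $I$ is a Morley sequence of real tuples over $h$, there is a model $M$ with $h\in\dcl(M)$ and $M\ind_{h}I$ such that $I$ is a coheir sequence over $M$.
\end{enumerate}
\end{fact}

\begin{lem}\label{bases}
In the situation of Fact \ref{set facts}, let $N$ be a model with $h\in\dcl(N)$, and let $e=\Cb(a/N)$.
\begin{enumerate}
\item If $a\ind^{K}_{h}N$, then $e\in\bdd(h)$.
\item If $h\in\dcl(e)$ and $e\in\bdd(h)$, then $a\ind^{K}_{h}N$.
\end{enumerate}
\end{lem}

\begin{proof}
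(1) Let $I$ be an $N$-indiscernible Morley sequence over $h$ beginning with $a$, and let $M$ be as in Fact \ref{set facts}(3). By extension for $\ind$, we may assume $M\ind_{h}IN$. Extract an $MN$-indiscernible sequence $I'$ from $I$. Then $I'\equiv_{M}I$ and $I'\equiv_{N}I$. Also $M\ind_{h}I'N$, since whether a formula with parameters in $N$ and an increasing tuple from $I$ forks over $h$ does not depend on the tuple. After an automorphism over $N$, we may assume $I'=I$.

Now $a\ind^{K}_{M}N$ by witnessing. Base monotonicity of $\ind$ gives $M\ind_{N}a$, so $a\ind^{K}_{N}M$. Choose a model $U\supseteq MN$ with $U\ind_{MN}a$. By Fact \ref{set facts}(1), $\tp(a/U)$ is a free extension of both $\tp(a/M)$ and $\tp(a/N)$. Hence $e\in\dcl(M)\cap\dcl(N)$, which is contained in $\bdd(h)$ by Lemma \ref{disjoint}(2).

(2) Let $p=\tp(a/N)$, and let $N,N'$ begin a Morley sequence over $h$. Then $N'\equiv_{\bdd(h)}N$, so $p\parallel p_{N'}$. Theorem \ref{two steps} gives $r\in S(D)$ with $p\sim r$ and $N\ind^{K}_{N'}D$. Note that $e$, and hence $h$, lies in $\dcl(N')\cap\dcl(D)$. Since $N\ind^{K}_{h}N'$, we get $N\ind^{K}_{h}D$. If $a'$ realizes a common free extension of $p$ and $r$, then $N\ind^{K}_{D}a'$, and therefore $N\ind^{K}_{h}a'$.
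\end{proof}

\begin{thm}\label{over sets}
Let $N$ be a model.
\begin{enumerate}
\item If $T$ has existence and $C\subseteq N$, then $a\ind^{K}_{C}N$ if and only if $\Cb(aC/N)\in\bdd(C)$.
\item If $T$ has existence for hyperimaginaries, then no $p\in S(N)$ Kim-forks over $\Cb(p)$, and $\Cb(p)\in\bdd(h)$ for every $h\in\dcl(N)$ over which $p$ does not Kim-fork.
\item If $T=T^{eq}$ has existence and eliminates hyperimaginaries, then weak canonical bases exist: for any $a$ and any $B=\acl(B)$, there is a smallest algebraically closed $C\subseteq B$ with $a\ind^{K}_{C}B$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), apply Lemma \ref{bases} to the tuple $aC$ and the base $C$, using Remark \ref{constants}. Part (2) is immediate from the same lemma.

For (3), choose a model $U\supseteq B$ with $a\ind^{K}_{B}U$, and a set $E$ interdefinable with $\Cb(a/U)$. If $C\subseteq B$ is algebraically closed and $a\ind^{K}_{C}B$, then $a\ind^{K}_{C}U$, so $E\subseteq C$ by Lemma \ref{bases}(1). In particular $E\subseteq B$. By Lemma \ref{bases}(2), $a\ind^{K}_{E}B$. A Morley sequence over $\acl(E)$ is a Morley sequence over $E$, so $a\ind^{K}_{\acl(E)}B$. Thus $\acl(E)$ is the required set.
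\end{proof}

\section{Forking and thorn-forking}\label{sec thorn}

Canonical bases allow us to describe Kim-independence without mentioning dividing. Under existence hypotheses, the next theorem is closely related to the results on collinearity in \cite{Kim, Bos}.

\begin{thm}\label{kernel}
Let $M$ be a model. Then $a\ind^{K}_{M}b$ if and only if there is an $Mb$-indiscernible sequence $\langle a_{i}:i\in\mathbb{Q}\rangle$ with $a_{0}=a$ and
\[
\dcl(Ma_{<0})\cap\dcl(Ma_{>0})=\dcl(M).
\]
\end{thm}

\begin{proof}
If $a\ind^{K}_{M}b$, some coheir sequence over $M$ beginning with $a$ is $Mb$-indiscernible. Stretch it to order type $\mathbb{Q}$. Then $a_{>0}\ind^{u}_{M}a_{<0}$, and Lemma \ref{disjoint}(1) applies.

Conversely, suppose such a sequence is given, and put $c_{i}=a_{i}M$. Take a Skolem expansion in which $\langle c_{i}:i\in\mathbb{Q}\rangle$ is indiscernible. Let $N$ be the Skolem hull of $c_{\neq 0}$, and let $p=\tp(c_{0}/N)$ in the original language. Each formula of $p$ is satisfied by $c_{i}$ for all $i$ close enough to $0$. So $p$ has a global extension $q$ finitely satisfiable in $\{c_{i}:i<0\}$.

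If an automorphism $\sigma$ fixes $c_{<0}$ pointwise, then $\sigma(q)=q$. Thus $q$ is a coheir of both $p$ and $\sigma(p)$, and $p\sim\sigma(p)$. This shows $\Cb(p)\in\dcl(c_{<0})$. In the same way $\Cb(p)\in\dcl(c_{>0})$. Hence $\Cb(a_{0}M/N)\in\dcl(M)$, and $a_{0}\ind^{K}_{M}N$ by Theorem \ref{canonical bases}(2). By indiscernibility, $\langle a_{i}:i<\omega\rangle$ is an $\ind^{K}$-Morley sequence over $M$, so $a\ind^{K}_{M}b$ by witnessing.
\end{proof}

We write $\thind$ for thorn-independence, computed in $T^{eq}$. A theory is \emph{rosy} if $\thind$ has local character. We need only the following, which holds in every theory.

\begin{fact}\cite{Ons, Adler}\label{thorn facts}
Work in $T^{eq}$.
\begin{enumerate}
\item $\thind$ satisfies invariance, monotonicity, extension and base monotonicity.
\item $a\ind_{C}b$ implies $a\thind_{C}b$, which implies $\acl(Ca)\cap\acl(Cb)=\acl(C)$.
\item If the lattice of algebraically closed sets is modular, then $T$ is rosy.
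\end{enumerate}
\end{fact}

\begin{thm}\label{thorn}
If $T$ is NSOP$_{1}$ and eliminates hyperimaginaries, then $\ind=\thind$ over arbitrary sets.
\end{thm}

\begin{proof}
We may assume $T=T^{eq}$. The first step follows the argument for simple theories in \cite{Ealy, Adler}.

\medskip
\noindent\textbf{Claim.} If $M$ is a model and $a\thind_{M}b$, then $a\ind^{K}_{M}b$.

\medskip
\noindent\emph{Proof of claim.} By extension and Erd\H{o}s--Rado, there is an $Mb$-indiscernible sequence $\langle a_{i}:i\in\mathbb{Q}\rangle$ with $a_{0}=a$, each term of which is thorn-independent over $M$ from any finitely many earlier terms. Suppose $c\in\acl(Ma_{<0})\cap\acl(Ma_{j_{1}}\dots a_{j_{n}})$, where $0<j_{1}<\dots<j_{n}$ and $n$ is least possible for $c$. If $n>0$, base monotonicity and Fact \ref{thorn facts}(2) give $c\in\acl(Ma_{j_{1}}\dots a_{j_{n-1}})$, a contradiction. So $\acl(Ma_{<0})\cap\acl(Ma_{>0})=M$. By elimination of hyperimaginaries, the condition of Theorem \ref{kernel} holds. \qed

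\medskip
Next, a formula $\varphi(x,b)$ that divides over $C$ Kim-divides over some model $M\supseteq C$. Indeed, let $\langle b_{i}:i\in\mathbb{Q}\rangle$ witness dividing, with $b_{0}=b$, and take a Skolem expansion in which it is $C$-indiscernible. Let $M$ be the Skolem hull of $Cb_{>1}$. Then $\langle b_{i}:i<1\rangle$ is $M$-indiscernible and $b_{i}\ind^{u}_{M}b_{<i}$ for $i<1$.

Now suppose that $a\thind_{C}B$ but $\tp(a/BC)$ implies $\bigvee_{j<n}\varphi_{j}(x,d_{j})$, where each $\varphi_{j}(x,d_{j})$ divides over $C$. Choose models $M_{j}\supseteq C$ over which these formulas Kim-divide. By extension, we may assume that $a$ is thorn-independent over $C$ from $B\cup\bigcup_{j}M_{j}d_{j}$. By base monotonicity and the claim, $a\ind^{K}_{M_{j}}d_{j}$ for all $j$. So $a$ satisfies none of the $\varphi_{j}(x,d_{j})$, a contradiction.
\end{proof}

\begin{cor}\label{rosy simple}
A rosy NSOP$_{1}$ theory that eliminates hyperimaginaries is simple.
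\end{cor}

\begin{proof}
By Theorem \ref{thorn}, forking has local character.
\end{proof}

\section{A rosy NSOP$_{1}$ theory which is not simple}

We now show that elimination of hyperimaginaries cannot be dropped from Corollary \ref{rosy simple}. The example resembles the theory of parametrized equivalence relations (see \cite{CR}), with inner products in place of equivalence relations. As in \cite{CW}, a real-valued function is coded by countably many relations. The difficulty is that quantifiers tend to define sharp inequalities between the values of such a function, and hence orders. To prevent this, we let each element point to some others and make small errors in its relations with them.

\subsection{The construction}

\begin{defn}
A \emph{Gram system} on a set $A$ is a function $v:A^{3}\to[-1,1]$ such that, for each $c\in A$, $v(c,\cdot,\cdot)$ is the Gram matrix of a family of unit vectors in a real Hilbert space.
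\end{defn}

The Gram systems on $A$ form a compact convex set, and the pullback of a Gram system along any map is a Gram system.

\begin{lem}\label{gram}
\begin{enumerate}
\item Gram systems on $A$ and $B$ that agree on $A\cap B$ have a common extension to $A\cup B$.
\item Let $A\subseteq B$ be finite, $v$ a Gram system on $B$, and $\eta>0$. Every Gram system on $A$ close enough to $v|_{A}$ extends to one on $B$ within $\eta$ of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $c\in A\cap B$, amalgamate the two Hilbert spaces orthogonally over the closed span of the vectors of $A\cap B$. For other $c$, assign new orthonormal vectors to the missing points.

(2) For $c\notin A$, keep $v(c,\cdot,\cdot)$. For $c\in A$, let $G$ and $G'$ be the old and new Gram matrices on $A$. Realize $v(c,\cdot,\cdot)$ in $\mathbb{R}^{B}$ so that the vectors of $A$ are the rows of $\sqrt{G}$, and replace these by the rows of $\sqrt{G'}$. This works because the square root is continuous on positive semidefinite matrices.
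\end{proof}

Enumerate $\mathbb{Q}\cap[-1,1]$ as $\langle r_{i}:i<\omega\rangle$, and set
\[
\varepsilon_{k}=2^{-k-2},\qquad\varepsilon_{\infty}=0,\qquad\delta_{0}=\varepsilon_{0}/2,\qquad\delta_{k}=\varepsilon_{2k}\delta_{k-1}/32\quad(k\geq 1).
\]
The $\delta_{k}$ decrease, and $2\delta_{k}\leq\varepsilon_{k}$.

A \emph{diagram} is a set $A$ with binary relations $\to_{k}$, called \emph{arrows of level $k$}, and ternary relations $R_{k}$, for $k<\omega$. Subsets carry the induced diagram. Two diagrams on the same set \emph{agree below $K$} if they have the same relations of index less than $K$. Put
\[
P_{k}(z)=\{z\}\cup\{y:z\to_{j}y\text{ for some }j\leq k\},\qquad P(z)=\bigcup_{k}P_{k}(z).
\]
A subset is \emph{closed} if no arrow leaves it.

A \emph{digit} is a pair $d=(i,t)$ with $i<\omega$ and $t\in A^{3}$. Its \emph{stage} $s(d)$ is the least $k\geq i$ such that $t\in P_{k}(z)^{3}$ for some entry $z$ of $t$, and is $\infty$ if there is no such $k$. It depends only on $i$ and the arrows among the entries of $t$. The \emph{slack} of $d$ under a Gram system $v$ is
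\[
\varepsilon_{s(d)}+v(t)-r_{i}\ \text{ if }R_{i}(t)\text{ holds},\qquad\varepsilon_{s(d)}+r_{i}-v(t)\ \text{ otherwise}.
\]
To \emph{set $d$ according to $v$} is to declare that $R_{i}(t)$ holds if and only if $v(t)\geq r_{i}$. The slack is then at least $\varepsilon_{s(d)}$. We impose the following conditions on a diagram.
\begin{enumerate}
\item[(D1)] At most one arrow of each level leaves any point, and the arrows form no loops or directed cycles.
\item[(D2)] Under some Gram system $v_{A}$ on $A$, every digit has non-negative slack.
\end{enumerate}

For every $\eta>0$, finitely many of the truth values $R_{i}(t)$ determine $v_{A}(t)$ to within $\eta$. Indeed, $s(i,t)\geq i$, so it suffices to take finitely many $i$ with $\varepsilon_{i}<\eta/4$ for which the $r_{i}$ are $\eta/4$-dense. Thus $v_{A}$ is unique and depends continuously on the diagram. For a finite set $Y$, let $W(Y)$ be the space of diagrams on $Y$ satisfying (D1) and (D2), with the product topology. It is totally disconnected. It is also compact, because the Gram systems on $Y$ form a compact set and $\varepsilon_{s(d)}$ depends continuously on the diagram.

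Suppose (D1) holds and $Y\subseteq P_{k}(z)\setminus\{z\}$. The \emph{$k$-pattern} $\pi$ of $z$ over $Y$ consists of the arrows of level at most $k$ from $z$ to $Y$, and the truth values of the digits $(i,t)$ such that $i\leq k$, $t\in(Y\cup\{z\})^{3}$ and $z$ is an entry of $t$. We call these the digits of $\pi$. As there are no cycles, their stages are determined by $\pi$, and they are at most $k$.

For a diagram $Y'\in W(Y)$, let $\mu_{\pi}(Y')$ be the maximum, over all Gram systems $w$ on $Y\cup\{z\}$ extending $v_{Y'}$, of the least slack under $w$ of a digit of $\pi$. The function $\mu_{\pi}$ is upper semicontinuous by compactness and lower semicontinuous by Lemma \ref{gram}(2). So we can fix a \emph{clopen} set $G_{\pi}\subseteq W(Y)$ with
\[
\{\mu_{\pi}\geq 2\delta_{k}\}\subseteq G_{\pi}\subseteq\{\mu_{\pi}>\delta_{k}\}.
\]
Patterns have no non-trivial automorphisms, so we can make this choice once for each $k$ and each isomorphism type of $k$-pattern. Our last condition is the following.
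\begin{enumerate}
\item[(D3)] For all $z$, $k$ and $Y\subseteq P_{k}(z)\setminus\{z\}$, the diagram on $Y$ lies in $G_{\pi}$, where $\pi$ is the $k$-pattern of $z$ over $Y$.
\end{enumerate}

Let $\CK$ be the class of diagrams satisfying (D1)--(D3). A diagram lies in $\CK$ if and only if all its finite subdiagrams do, and the members of $\CK$ on a finite set $Y$ form a compact subset of $W(Y)$. So $\CK$ is universally axiomatizable. Since $2\delta_{k}\leq\varepsilon_{k}$, it contains every diagram without arrows whose digits are set according to a Gram system.

\begin{lem}\label{gluing}
Suppose the diagrams $A_{j}\in\CK$ agree on their intersections, and give $A=\bigcup_{j}A_{j}$ the union of their arrows. Assume that (D1) holds, that each $P(z)$ is contained in some $A_{j}$, and that a Gram system $v$ on $A$ extends all the $v_{A_{j}}$. Then setting the remaining digits according to $v$ gives a member of $\CK$.

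In particular, two members $A$ and $B$ of $\CK$ that agree on $A\cap B$ can be amalgamated on $A\cup B$ if $A\cap B$ is closed in $B$, and $A$ is closed in the amalgam.
\end{lem}

\begin{proof}
The system $v$ witnesses (D2), and each instance of (D3) lies inside one $A_{j}$. In the special case no arrow leaves $A$, which gives the first two assumptions. Lemma \ref{gram}(1) gives the third.
\end{proof}

The next lemma is the reason for the arrows.

\begin{lem}\label{open}
Let $B\in\CK$ be finite, $Y$ closed in $B$, and $K<\omega$. There is $K'<\omega$ with the following property. Every $Y'\in\CK$ that agrees with $Y$ below $K'$ is a closed subdiagram of some $B'\in\CK$ that agrees with $B$ below $K$.
\end{lem}

\begin{proof}
List $B\setminus Y$ so that arrows go from later points to earlier ones. By induction along this list, we may assume $B=Y\cup\{z\}$, where no arrow enters $z$. Write $Y=\{y_{0},\dots,y_{n-1}\}$ and $X=P(z)$. Increasing $K$, we may assume $K>n$ and $X=P_{K-1}(z)$. Let $\pi$ be the $(K-1)$-pattern of $z$ over $X\setminus\{z\}$.

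By (D3) and Lemma \ref{gram}(1), some Gram system on $B$ extending $v_{Y}$ gives every digit of $\pi$ slack greater than $\delta_{K-1}$. So, by Lemma \ref{gram}(2), if $K'\geq K$ is large enough, then $v_{Y'}$ has extensions $w_{0}$ and $w_{1}$ to $B$ such that
\begin{itemize}
\item $w_{0}$ is within $2\delta_{K}$ of $v_{B}$;
\item $w_{1}$ gives every digit of $\pi$ slack at least $\delta_{K-1}$.
\end{itemize}
Let $\lambda=\varepsilon_{2K}/8$ and $w=(1-\lambda)w_{0}+\lambda w_{1}$. We define $B'\supseteq Y'$ as follows. The arrows leaving $z$ are those of $B$ of level less than $K$, together with $z\to_{K+j}y_{j}$ for $j<n$. A digit $(i,t)$ in which $z$ occurs is set as in $B$ if $i<K$, and according to $w$ if $i\geq K$. Then (D1) holds, and $B'$ agrees with $B$ below $K$.

We estimate the slack in $B'$, under $w$, of a digit $d=(i,t)$ in which $z$ occurs.
\begin{itemize}
\item If $i<K$ and $t\in X^{3}$, then $d$ is a digit of $\pi$ and has the same stage in $B$ and $B'$. Its slack is at least $\lambda\delta_{K-1}-2\delta_{K}=2\delta_{K}$.
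\item If $i<K$ and $t\notin X^{3}$, then $d$ has stage $\infty$ in $B$ and stage less than $2K$ in $B'$. Its slack is at least $\varepsilon_{2K}-2\delta_{K}-2\lambda\geq 2\delta_{K}$.
\item If $i\geq K$, its slack is at least $\varepsilon_{s(d)}$.
\end{itemize}
So $w$ witnesses (D2). For $k\geq K$, every digit of a $k$-pattern of $z$ has slack at least $2\delta_{k}$, so (D3) holds for $z$ and $k$. For $k<K$, the $k$-patterns of $z$ are the same as in $B$. There are finitely many of these and the corresponding sets $G$ are open, so (D3) holds for them if $K'$ is large enough. The other instances of (D3) lie inside $Y'$.
\end{proof}

We now view the members of $\CK$ as structures in the language $L$ consisting of the $R_{k}$ and unary functions $f_{k}$. Here $f_{k}(z)=y$ if $z\to_{k}y$, and $f_{k}(z)=z$ if no arrow of level $k$ leaves $z$. The substructures are the closed sets, and we write $\cl(A)$ for the one generated by $A$.

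Let $T_{*}$ consist of the axioms of $\CK$ and, for all $Y,B,K$ and a corresponding $K'$ from Lemma \ref{open}, the following axiom: every tuple $\bar y$ of distinct elements that agrees with $Y$ below $K'$ extends to a tuple $\bar y\bar z$ of distinct elements that agrees with $B$ below $K$, and contains $f_{k}(z)$ for all $z$ in $\bar z$ and $k<K$.

\begin{prop}\label{QE}
The theory $T_{*}$ is consistent and complete, and eliminates quantifiers. If $\MM\models T_{*}$ is a monster model, $A\subseteq\MM$ is closed, and $A$ is a substructure of a small $C\in\CK$, then $C$ embeds into $\MM$ over $A$. Algebraic closure in $\MM$ is $\cl$.
\end{prop}

\begin{proof}
By Lemmas \ref{open} and \ref{gluing}, any instance of an axiom over a member of $\CK$ can be satisfied in an extension in $\CK$. A union of a chain gives a model.

For the embedding property, fix $K$ and a finite $B_{0}\subseteq C$. Let $B$ consist of $B_{0}$ and the $f_{k}(b)$ with $b\in B_{0}$ and $k<K$. Then $Y=B\cap A$ is closed in the diagram $B$. The axiom for $(Y,B,K)$, applied to $Y$ itself, gives an injection $B\to\MM$ over $Y$. On $B_{0}$ it preserves the formulas $R_{k}(x,y,z)$ and $f_{k}(x)=y$ for $k<K$, and their negations. Compactness gives the embedding. Quantifier elimination and completeness follow by back-and-forth. By Lemma \ref{gluing}, any number of copies of an extension of a closed set can be amalgamated disjointly over it, so $\acl=\cl$.
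\end{proof}

\subsection{Properties of $T_{*}$}

We work in $\MM\models T_{*}$ and write $v=v_{\MM}$. Note that $v(t)$ is a continuous function of $\tp(t)$. All the amalgams below are unions of closed pieces, so to apply Lemma \ref{gluing} we need only supply a Gram system.

\begin{lem}\label{nsop1}
The theory $T_{*}$ is NSOP$_{1}$ and is not simple.
\end{lem}

\begin{proof}
For $c\in\MM$, regard the elements of $\MM$ as unit vectors with inner product $v(c,\cdot,\cdot)$, and let $H_{c}(A)$ be the closed span of $A$. Say that closed sets $A,B\supseteq M$ are \emph{orthogonal} over a model $M$ if $A\cap B=M$ and, for all $c\in M$, the spaces $H_{c}(A)\ominus H_{c}(M)$ and $H_{c}(B)\ominus H_{c}(M)$ are orthogonal.

If $a\ind^{u}_{M}b$, then $\cl(Ma)$ and $\cl(Mb)$ are orthogonal over $M$. To see this, let $x\in\cl(Ma)$ and $y\in\cl(Mb)$. Then $x\ind^{u}_{M}y$, so $x=y$ implies $y\in M$. Given $c\in M$ and $\eta>0$, let $y'$ be a finite linear combination of elements of $M$ within $\eta$ of the projection of $y$ to $H_{c}(M)$. The condition $|\langle m,y-y'\rangle|\leq\eta$ on $m$ is type-definable over $My$ and holds throughout $M$, so it holds of $x$. Now let $\eta$ tend to $0$.

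By \cite[Theorem 5.7]{CR}, a theory is NSOP$_{1}$ if the following holds: whenever $a_{0}b_{0}\equiv_{M}a_{1}b_{1}$, $b_{1}\ind^{u}_{M}b_{0}$ and $b_{i}\ind^{u}_{M}a_{i}$ for $i=0,1$, there is $a$ with $ab_{0}\equiv_{M}ab_{1}\equiv_{M}a_{0}b_{0}$. Given such data, let $B_{i}=\cl(Mb_{i})$ and let $A$ be a new copy of $\cl(Ma_{0})$ over $M$. We have diagrams on $A\cup B_{0}$, $A\cup B_{1}$ and $B_{0}\cup B_{1}$, in each of which the two parts are orthogonal over $M$. Their Gram systems have a common extension. For $c\in M$, take the orthogonal sum of the three spaces over $H_{c}(M)$. Any other $c$ belongs to just two of the three diagrams, and we amalgamate its two Gram matrices as in Lemma \ref{gram}(1). Glue, and embed the result in $\MM$ over $B_{0}\cup B_{1}$. The image of $A$ gives $a$.

For non-simplicity, take distinct $c_{i},b_{j}$ ($i,j<\omega$) forming a closed set without arrows, on which all the Gram matrices are identity matrices. Let $r_{k}=3/4$. The formula $R_{k}(c_{i},x,b_{j})$ implies $v(c_{i},x,b_{j})\geq 1/2$. So $\{R_{k}(c_{i},x,b_{j}):j<\omega\}$ is $5$-inconsistent for each $i$, by Bessel's inequality. On the other hand, for any $g:\omega\to\omega$ we can add a point $x$ without arrows such that $v(c_{i},x,b_{g(i)})=1$ for all $i$, and set the new digits according to $v$. Thus $\{R_{k}(c_{i},x,b_{g(i)}):i<\omega\}$ is consistent, and $T_{*}$ has TP$_{2}$.
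\end{proof}

\begin{lem}\label{wei}
Every imaginary $e$ of $T_{*}$ is definable over $C=\acl^{eq}(e)\cap\MM$.
\end{lem}

\begin{proof}
Write $e=g(a)$ with $g$ definable over $\emptyset$, and let $A=\cl(Ca)$. For $A'\equiv_{C}A$ write $g(A')$ for the corresponding conjugate of $e$. By a \emph{pair} we mean $(A_{0},A_{1})$ with $A_{0}\equiv_{C}A_{1}\equiv_{C}A$ and $A_{0}\cap A_{1}=C$. Call it \emph{good} if $g(A_{0})=g(A_{1})$. For any two conjugates of $A$ over $C$ there is a third that forms a pair with each. So it suffices to show that all pairs are good. By P.~M. Neumann's lemma, there is a good pair $(A,A')$.

Let $u$ be the Gram system on $A_{0}\cup A_{1}$ pulled back from $v_{A}$ along the map that identifies both copies with $A$. First, any pair with Gram system $u$ is good. Indeed, attach a third copy $A_{2}$ so that $(A_{0},A_{2})$ and $(A_{1},A_{2})$ are both isomorphic to $(A,A')$. This is possible by Lemma \ref{gluing}, using the Gram system pulled back from $A\cup A'$. After embedding over $A_{0}\cup A_{1}$, we get $g(A_{0})=g(A_{2})=g(A_{1})$.

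The types over $C$ of pairs that are not good form a compact set, and the Gram system of a pair depends continuously on its type. So there is $n\geq 2$ such that every pair whose Gram system is uniformly within $2/n$ of $u$ is good.

Now let $(A_{0},A_{n})$ be any pair. Add copies $A_{1},\dots,A_{n-1}$ of $A$, disjoint over $C$. For $m<n$, let $\rho_{m}:\bigcup_{j\leq n}A_{j}\to A_{0}\cup A_{n}$ send $A_{j}$ canonically onto $A_{0}$ if $j\leq m$, and onto $A_{n}$ if $j>m$. Let $w$ be the average of the $n$ pullbacks of $v$ along these maps. Then $w$ agrees with $v$ on $A_{0}\cup A_{n}$, and with the copy of $v_{A}$ on each $A_{j}$. On $A_{j}\cup A_{j+1}$, every pullback with $m\neq j$ equals $u$, so $w$ is within $2/n$ of $u$ there. Glue using $w$, and embed over $A_{0}\cup A_{n}$. Each pair $(A_{j},A_{j+1})$ is good, so $g(A_{0})=g(A_{n})$.
\end{proof}

\begin{thm}\label{example}
There is a countable rosy NSOP$_{1}$ theory which is not simple. No rosy NSOP$_{1}$ theory which is not simple eliminates hyperimaginaries.
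\end{thm}

\begin{proof}
By Lemma \ref{wei} and Proposition \ref{QE}, the map $E\mapsto E\cap\MM$ is an isomorphism from the lattice of algebraically closed subsets of $\MM^{eq}$ onto the lattice of closed subsets of $\MM$. Unions and intersections of closed sets are closed, so this lattice is distributive. By Fact \ref{thorn facts}(3), $T_{*}$ is rosy. The rest is Lemma \ref{nsop1} and Corollary \ref{rosy simple}.
\end{proof}

The construction needs infinitely many arrows at a point, so the algebraic closure of a single element can be infinite and can contain infinite chains of closed sets. We do not know whether this can be avoided.

\begin{quest}
Is every superrosy NSOP$_{1}$ theory simple?
\end{quest}

\begin{quest}
In an $\aleph_{0}$-categorical NSOP$_{1}$ theory, is every canonical base interdefinable with a set of imaginaries?
\end{quest}

\end{document}
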